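\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathscr O}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\cV}{\mathscr V}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Gauduchon degrees and stability on proper rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

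\begin{abstract}
Every connected smooth proper rigid space over an algebraically closed nonarchimedean field carries a degree function that is positive on divisors and gives rise to Harder--Narasimhan filtrations.
No projective reduction is required.
In characteristic zero semistability is preserved by tensor products, and over $p$-adic fields the Higgs bundles attached to representations of the fundamental group are semistable of degree zero.
The proof rests on a Harnack inequality, which also shows that the wild ramification of an \'etale cover is controlled, uniformly in the cover, by its ramification over any nonempty open subset.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a connected smooth proper rigid space of positive dimension over a complete algebraically closed nonarchimedean field~$K$.
To speak of semistable sheaves on~$X$ one needs a homomorphism
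\[
 \deg \colon \Pic(X) \longrightarrow \R
\]
that is positive on effective divisors.
Li \cite{Li20} developed stability for rigid spaces having a formal model with projective special fibre, a condition that plays the role of the K\"ahler condition.
Over the complex numbers no K\"ahler condition is needed.
Every compact complex manifold has a Gauduchon metric \cite{Gau77}, such a metric defines a degree, and Harder--Narasimhan filtrations exist for it \cite{Bru01}.

As far as we know, the nonarchimedean counterpart has been missing.
In particular, the $p$-adic Simpson correspondence holds on all smooth proper rigid spaces \cite{Heu25}, but there was no notion of semistable Higgs bundle in that generality.
Our main result supplies one.
For a coherent sheaf we put $\deg \cF = \deg \det \cF$ and, if the rank is positive, $\mu(\cF) = \deg \cF/\rk \cF$.

\begin{theorem} \label{main}
 There is a homomorphism $\deg \colon \Pic(X) \to \R$ with the following properties.
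 \begin{enumerate}
  \item[(a)] $\deg \cO(D) \ge 1$ for every prime divisor~$D$ on~$X$.
  \item[(b)] If $S$ is affinoid and $L$ is a line bundle on $X \times S$, then $z \mapsto \deg L_z$ is bounded on~$S(K)$.
  \item[(c)] Every torsion free coherent sheaf on~$X$ has a unique filtration with torsion free semistable quotients of strictly decreasing slopes.
  \item[(d)] If $K$ has characteristic zero, the tensor product of two semistable sheaves is semistable modulo torsion.
  \item[(e)] If $K$ is a complete extension of~$\Q_p$, the Higgs bundle attached by the $p$-adic Simpson correspondence to a continuous representation $\pi_1(X) \to \GL_r(K)$ is semistable of degree zero.
 \end{enumerate}
\end{theorem}

Such a degree cannot in general be an intersection number.
Take the Hopf surface $X = (\A^2 \setminus \{0\})/q^{\mathbb Z}$ with $0 < |q| < 1$.
For $a \in K^\times$ let $L_a$ be the line bundle whose sections satisfy $f(qz) = a f(z)$.
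These bundles form a connected family containing $L_1 = \cO$.
A coordinate of~$\A^2$ is a section of~$L_q$ vanishing along an elliptic curve, so~(a) forces $\deg L_q > 0$.
Thus the degree varies in families, and boundedness as in~(b) takes the place of constancy.

The inequality behind Theorem~\ref{main} has a second application.
After fixing coordinate charts on~$X$, the wild ramification of a finite \'etale cover $Y \to X$ near $x \in X(K)$ is measured by the radius $\rho_Y(x)$ of the largest ball around~$x$ over which $Y$ splits (see Section~\ref{sect_ramification}).

\begin{theorem} \label{ramification}
 For every nonempty open subset $B \subseteq X$ there is $\kappa > 0$ such that
 \[
  \inf_{x \in X(K)} \rho_Y(x) \ \ge\ \kappa \inf_{x \in B(K)} \rho_Y(x)
 \]
 for all finite \'etale covers $Y \to X$.
\end{theorem}

The constant does not depend on the degree of the cover, although both sides can become arbitrarily small.
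Properness is essential.
Over~$\mathbb C_p$ the cover $y^{p^m} = 1 + pT^N$ of the closed unit disc, with $N > m$ prime to~$p$, splits over $|T| \le |p|$, while its splitting radius at $T = 1$ tends to zero as $m$ grows.
For curves the variation of wild ramification is well understood through convexity, see \cite{Lue93} and \cite{Ram05}.
The space~$X$, however, need not contain any complete curve.

We now outline the proof.
In Section~\ref{sect_smallness} we show that a bounded function on a connected smooth space that is small on one open set is small on every compact set.
This is an estimate in the tradition of Izumi's theorem \cite{Izu85}, \cite{BFJ14}.
On a proper space it yields a Harnack inequality for local plurisubharmonic functions that agree on overlaps up to a factor~$e^c$ (Proposition~\ref{harnack}).
The loss in this inequality is \emph{linear} in~$c$.
As in Siegel's use of the Schwarz lemma on compact manifolds \cite{Sie55}, we deduce a bound for the zeros of a section, again linear in~$c$ (Proposition~\ref{zeros}).
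This produces a subadditive function on $\Pic(X)$, and the degree is a homomorphism lying below it.
The idea of obtaining metrics from the Hahn--Banach theorem is familiar in complex geometry, see \cite{HL83}.

Section~\ref{sect_smallness} is local, and properness enters from Section~\ref{sect_harnack} on.
The characteristic of~$K$ is arbitrary unless we say otherwise.

\section{Setup and notation}

The absolute value of~$K$ is nontrivial.
We regard rigid spaces as separated strictly $K$-analytic spaces in the sense of Berkovich, and topological terms refer to the Berkovich topology.
All affinoid domains are strictly affinoid.
A space is called \emph{smooth} if it is smooth in Berkovich's sense, which includes having no boundary.
Proper spaces are compact and have no boundary.

For a real valued function~$\phi$ and a subset~$S$ of its domain we write $\phi_S = \sup_S \phi$, and in particular $|g|_S$ for an analytic function~$g$.
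We use the following facts from \cite{Ber90}, \S\S~2.1, 2.4 and 2.5.
The $K$-points of an affinoid are dense and lie in its interior.
Its interior consists of the points reducing to closed points.
Its Shilov boundary is the finite set of points reducing to generic points.
In particular, every Shilov point is the unique Shilov point of some affinoid subdomain.

A coherent sheaf on~$X$ is a perfect complex and has a determinant \cite{KM76}.
Determinants are multiplicative in short exact sequences.
The determinant of a torsion sheaf is $\cO(D)$ for an effective divisor~$D$.
For $\cF$ torsion free of rank~$k$ it is $(\bigwedge^k \cF)^{\vee\vee}$.
If $D = \sum n_a D_a$ with distinct prime divisors~$D_a$, we put $|D| = \sum n_a$.

By compactness we can fix finitely many triples
\[
 Z_i \subseteq \Omega_i \subseteq U_i \subseteq X
\]
such that $Z_i$ and~$U_i$ are connected affinoid domains, $\Omega_i$ is connected and open in~$X$, and the interiors of the~$Z_i$ cover~$X$.
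We also arrange that each~$U_i$ has \emph{coordinates}, that is, $n = \dim X$ functions whose differentials form a basis of~$\Omega^1_{U_i}$.
The rings $\cO(U_i)$ are regular domains, and the intersections $U_i \cap U_j$ are affinoid.

\section{Propagation of smallness} \label{sect_smallness}

Let $S$ and~$T$ be subsets of a smooth space~$V$.
We say that $S$ \emph{controls}~$T$ if there is $\theta \in (0,1]$ such that
\[
 |g|_T \le |g|_S^{\,\theta} \qquad \text{for all } g \in \cO(V) \text{ with } |g|_V \le 1.
\]
This relation is transitive.
A set that controls the finitely many Shilov points of an affinoid domain controls the whole domain.
Hence a set that controls every point controls every compact subset.

\subsection{Curves}

\begin{lemma} \label{curves}
 Let $\Gamma$ be a connected open subset of a smooth projective curve over a complete algebraically closed extension of~$K$.
 Then every nonempty open subset $B \subseteq \Gamma$ controls every point $x \in \Gamma$.
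\end{lemma}

\begin{proof}
 Replacing~$x$ by the Shilov points of an affinoid neighborhood, we may assume that $x$ has type~2.
 Pick a point $b \in B$ of type~2 and an injective path from~$b$ to~$x$ in~$\Gamma$.
 Let $\Gamma_0 \subseteq \Gamma$ be a finite union of affinoid domains containing the path in its interior.
 Its topological boundary is a finite set of points of type~2.
 Choose a semistable vertex set of the projective curve containing this boundary, $b$, and~$x$ (see \cite{BPR13}).
 The path then consists of finitely many edges of the skeleton.

 Let $a$ be a vertex on the path.
 The open discs and annuli adjacent to~$a$ meet~$\Gamma_0$ and avoid its boundary, so they lie in~$\Gamma$.
 Let $m$ be the number of directions at~$a$ that lead into annuli, and let~$\ell_0$ be the least length of these annuli.

 Take $g \ne 0$ with $|g|_\Gamma \le 1$ and put $u = -\log|g| \ge 0$.
 The outgoing slopes of~$u$ at~$a$ are the orders of a rational function on the residue curve, so their sum is zero.
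 The slope into a disc is nonnegative.
 On the skeleton of an annulus $u$ is concave and nonnegative, so the slope into an annulus is at least $-u(a)/\ell_0$.
 Every outgoing slope is therefore at most $m\,u(a)/\ell_0$.
 If $a'$ is joined to~$a$ by an edge of length~$\ell$, concavity gives
 \[
  u(a') \le (1 + m\ell/\ell_0)\, u(a).
 \]
 Following the path, we get $u(b) \le C u(x)$ with $C \ge 1$ independent of~$g$.
 We take $\theta = 1/C$.
\end{proof}

\subsection{Higher dimension}

We recall Berkovich's theorem on elementary fibrations (\cite{Ber93}, Theorem~3.7.2).
Let $V \to S'$ be a separated smooth morphism of pure relative dimension one between good spaces, and let $x \in V$.
Then there are an \'etale morphism $S \to S'$ and an open subset $W \subseteq V \times_{S'} S$ containing a point over~$x$ such that
\[
 W \cong \overline W \setminus \coprod_{j} (S \times E_j)
\]
over~$S$.
Here $\overline W \to S$ is a smooth proper family of geometrically connected curves, it contains finitely many disjoint open subsets $S \times D_j$ with open discs~$D_j$, and $E_j \subset D_j$ is a closed disc.
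The geometric fibres of $W \to S$ are connected.
If $V$ lies in an affinoid, it contains no complete curve, so there is at least one disc.

\begin{proposition} \label{control}
 In a connected smooth space~$V$ every nonempty open subset controls every compact subset.
\end{proposition}

\begin{proof}
 Suppose the assertion holds for two open subsets $V_1$ and~$V_2$ that meet.
 A nonempty open subset of~$V_1$ controls a nonempty affinoid domain in $V_1 \cap V_2$, which in turn controls every point of~$V_2$.
 Since $V$ is connected, it is therefore enough to find around each point one open neighborhood for which the assertion holds.
 Moreover, the assertion passes from a space to its image under an \'etale morphism.

 We use induction on $n = \dim V$, the case $n = 0$ being trivial.
 Locally, $V$ is smooth of relative dimension one over~$\A^{n-1}$.
 So it suffices to treat an elementary fibration $\varphi \colon W \to S$ as above, with $S$ connected and smooth of dimension $n-1$.
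 Choosing a small closed disc $E \subset D_1 \setminus E_1$, we obtain $S \times E \subseteq W$.
 We identify~$E$ with the unit disc with coordinate~$T$.

 Let $B \subseteq W$ be nonempty and open, let $x \in W$, and put $s = \varphi(x)$.
 As $\varphi$ is open, $\varphi(B)$ contains a nonempty affinoid domain~$S_0$.
 Each Shilov point of $S_0 \times E$ lies in a fibre of~$\varphi$ meeting~$B$.
 Applying Lemma~\ref{curves} to the corresponding geometric fibres, we see that $B$ controls $S_0 \times E$.

 On $S \times E$ a function~$g$ with $|g|_W \le 1$ has an expansion $\sum g_k T^k$ with $g_k \in \cO(S)$ and $|g_k|_S \le 1$.
 By induction there is~$\theta$, independent of $g$ and~$k$, such that
 \[
  |g_k(s)| \le |g_k|_{S_0}^{\,\theta} \le |g|_{S_0 \times E}^{\,\theta}.
 \]
 So $S_0 \times E$ controls the fibre of $S \times E$ over~$s$.
 This disc has nonempty interior in $\varphi^{-1}(s)$, and by Lemma~\ref{curves} it controls~$x$.
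\end{proof}

\section{The Harnack inequality} \label{sect_harnack}

Let $L$ be a line bundle on an affinoid~$U$.
A \emph{seminorm} on~$L$ is a family of seminorms on its fibres.
It is \emph{elementary} if it has the form
\[
 \|s\|(x) = \max_j |t_j(s^{\otimes k})(x)|^{1/k}
\]
for some $k \ge 1$ and finitely many $t_j \in L^{-k}(U)$.
Generators of $L^{-1}(U)$ define a continuous norm $\|\cdot\|_0$ in this way.

\begin{definition}
 A seminorm $\|\cdot\|$ is \emph{plurisubharmonic (psh)} if the function $\|\cdot\|/\|\cdot\|_0$ on~$U$ is a uniform limit of functions $\|\cdot\|_\nu/\|\cdot\|_0$ with $\|\cdot\|_\nu$ elementary.
 A \emph{psh function} is a function of the form $\|1\|$ for a psh seminorm on~$\cO_U$.
\end{definition}

Our convention is thus multiplicative.
Passing to a common exponent~$k$, one sees that finite maxima and tensor products of elementary seminorms are elementary.
The same then holds for psh seminorms.
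If $\|\cdot\|$ is psh and $s \in L(U)$, then $\|s\|$ is a psh function, and psh functions are continuous.

\begin{lemma} \label{pushforward}
 Let $f \colon U' \to U$ be finite \'etale of constant degree and $t \in (f^*L^{-1})(U')$.
 Then $\|s\|(x) = \max_{f(y) = x} |t(s)(y)|$ is an elementary seminorm on~$L$.
\end{lemma}

\begin{proof}
 The characteristic polynomial of~$t$ has coefficients $\sigma_l \in L^{-l}(U)$.
 By the Newton polygon, the largest absolute value of a root is $\max_l |\sigma_l(s^{\otimes l})(x)|^{1/l}$.
\end{proof}

\begin{lemma} \label{three}
 For a nonempty open subset $B \subseteq \Omega_i$ and a compact subset $Z \subseteq \Omega_i$ there is $\theta \in (0,1)$ such that
 \[
  \phi_Z \le \phi_B^{\,\theta}\, \phi_{U_i}^{\,1-\theta}
 \]
 for every psh function~$\phi$ on~$U_i$.
\end{lemma}

\begin{proof}
 For $\phi = |g|$ this follows from Proposition~\ref{control} by scaling, because $|K^\times|$ is dense in~$\R_{>0}$.
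 The inequality is preserved by roots, maxima, and uniform limits.
\end{proof}

In the next statement suprema are taken over $K$-points.
For psh functions on open sets or affinoid domains this makes no difference.

\begin{proposition} \label{harnack}
 Let $B$ be a nonempty open subset of~$X$ contained in~$U_k$.
 There is a constant~$A_B$ with the following property.
 Let $c \ge 0$, and for each~$i$ let $\phi_i$ be a bounded function on~$U_i(K)$ that is a supremum of psh functions.
 If $\phi_i \le e^c \phi_j$ on $(U_i \cap U_j)(K)$ for all $i,j$, then
 \[
  \max_i\, (\phi_i)_{U_i} \le e^{A_B c}\, (\phi_k)_B.
 \]
\end{proposition}

\begin{proof}
 We may normalize the left hand side to be~$1$.
 For affinoid~$Z$ the inequality of Lemma~\ref{three} passes to suprema, so it applies to the~$\phi_i$.
 Put $a_i = -\log (\phi_i)_{Z_i} \in [0,\infty]$.
 Since the~$Z_i$ cover~$X$, we have $a_i \le c$ for at least one~$i$.

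 Suppose the interiors of $Z_i$ and~$Z_j$ have nonempty intersection~$B_{ij}$.
 On~$B_{ij}$ we have $\phi_i \le e^{c - a_j}$.
 Lemma~\ref{three} gives $a_i \ge \theta(a_j - c)$, that is,
 \[
  a_j \le a_i/\theta + c,
 \]
 where $\theta$ depends only on the covering.
 As $X$ is connected, it follows that $a_i \le A_0 c$ for all~$i$, with $A_0$ depending only on the covering.

 Finally we shrink~$B$ so that it lies in some~$Z_i$.
 Applying Lemma~\ref{three} to $B$ and~$Z_i$, with exponent~$\theta_B$, we obtain
 \[
  (\phi_k)_B \ge e^{-c} (\phi_i)_B \ge e^{-c - A_0c/\theta_B}. \qedhere
 \]
\end{proof}

\section{Ramification of \'etale covers} \label{sect_ramification}

Let $U \subseteq X$ be an affinoid domain with coordinates $t = (t_1,\dots,t_n)$.
For small $r_0 \in |K^\times|$ the map $(x,y) \mapsto (x,t(y)-t(x))$ identifies a tube around the diagonal in $U \times U$ with $U \times \D(r_0)$, where $\D(r_0)$ is the closed polydisc of radius~$r_0$ (\cite{Kie67}, Theorem~1.18).
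We choose one~$r_0$ that works for all $U_i$ and all $U_i \cap U_j$, with either set of coordinates.
For $x \in U_i(K)$ and $r \le r_0$ we obtain an open ball $B_i(x,r) \subseteq U_i$ of radius~$r$ centered at~$x$.

The coordinates of~$U_j$ are bounded on $U_i \cap U_j$.
By Cauchy's estimate there is thus $C \ge 1$ such that
\begin{equation} \label{balls}
 B_i(x,r/C) \subseteq B_j(x,r) \qquad \text{for } x \in (U_i \cap U_j)(K),\ r \le r_0.
\end{equation}

\begin{definition}
 For a finite \'etale cover $Y \to X$ and $x \in U_i(K)$, let $\rho_{Y,i}(x)$ be the supremum of all $r \le r_0$ such that $Y$ is a disjoint union of sections over $B_i(x,r)$.
 We let $\rho_Y(x)$ be the minimum of the $\rho_{Y,i}(x)$ over all~$i$ with $x \in U_i$.
\end{definition}

The following lemma is the usual description of a radius of convergence by Taylor coefficients, as in \cite{BDV07}.

\begin{lemma} \label{radius}
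 The function $1/\rho_{Y,i}$ on $U_i(K)$ is bounded and is a supremum of psh functions.
\end{lemma}

\begin{proof}
 Let $U'$ be the preimage of~$U_i$ in~$Y$.
 The coordinates of~$U_i$ are coordinates on~$U'$, so the Hasse derivatives $\partial^{[\alpha]}$ act on~$\cO(U')$.
 Choose generators $g_1,\dots,g_m$ of the $\cO(U_i)$-module $\cO(U')$ with $|g_l|_{U'} \le 1$.
 For $\alpha \ne 0$ put
 \[
  \psi_\alpha(x) = \max_l\, \max_{y \mapsto x}\, |\partial^{[\alpha]} g_l(y)|^{1/|\alpha|}.
 \]
 These functions are psh by Lemma~\ref{pushforward}.

 Let $r \le r_0$.
 If $Y$ splits over $B_i(x,r)$, then the Taylor series of~$g_l$ at any point over~$x$ converges on this ball and is bounded by~$1$.
 Hence $\psi_\alpha(x) \le 1/r$ for all~$\alpha$.
 Conversely, suppose these inequalities hold.
 Then the Taylor homomorphism $\cO(U') \to K[[T_1,\dots,T_n]]$ at a point~$y$ over~$x$ sends the~$g_l$ and all elements of~$\cO(U_i)$ to series converging on $B_i(x,r)$.
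 It therefore defines a section of~$Y$ over the ball passing through~$y$.
 As this holds for every~$y$, the cover splits.
 We conclude that
 \[
  1/\rho_{Y,i} = \max\big(1/r_0,\ \sup_{\alpha \ne 0} \psi_\alpha\big).
 \]
 Boundedness follows from the existence of a tube around the diagonal of~$U'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ramification}]
 We may shrink~$B$ and assume $B \subseteq U_k$.
 By~\eqref{balls} the functions $\phi_i = 1/\rho_{Y,i}$ satisfy $\phi_i \le C\phi_j$ on overlaps.
 By Lemma~\ref{radius} we can apply Proposition~\ref{harnack} with $c = \log C$.
 This gives the assertion with $\kappa = C^{-A_B}$.
\end{proof}

For an open subset $B \subseteq X$ and $r \le r_0$, let $N(B,r)$ be the closed normal subgroup of~$\pi_1(X)$ generated by the images of the fundamental groups of all balls $B_i(x,r)$ with $x \in (B \cap U_i)(K)$.
The groups $N(X,r)$ form a ramification filtration of~$\pi_1(X)$.

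\begin{corollary}
 For every nonempty open $B \subseteq X$ there is $\kappa > 0$ such that $N(X,\kappa r) \subseteq N(B,r)$ for all $r \le r_0$.
\end{corollary}

\begin{proof}
 Apply Theorem~\ref{ramification} to the Galois covers corresponding to the finite quotients of $\pi_1(X)/N(B,r)$.
\end{proof}

\section{Weights on line bundles} \label{sect_weights}

\subsection{Construction of weights}

\begin{definition}
 Let $L$ be a line bundle on~$X$ and $c \ge 0$.
 A \emph{weight of level~$c$} on~$L$ is a family of psh seminorms $\|\cdot\|_i$ on $L|_{U_i}$, not all identically zero, such that $\|\cdot\|_i \le e^c \|\cdot\|_j$ on $U_i \cap U_j$ for all~$i,j$.
\end{definition}

A weight of level~$c$ is a substitute for a singular metric whose curvature is bounded above by~$c$.

\begin{lemma} \label{tensor_weights}
 If $L$ and~$L'$ have weights of levels $c$ and~$c'$, then $L \otimes L'$ has a weight of level $c + c'$.
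\end{lemma}

\begin{proof}
 We take the tensor products of the seminorms and have to check that they are not all zero.
 The locus where a weight is nonzero is a well defined open subset of~$X$, and it suffices to show that it is dense.
 If a weight vanishes on a nonempty open subset of~$\Omega_i$, then Lemma~\ref{three}, applied to $\|s\|_i$ for all $s \in L(U_i)$, shows that it vanishes on~$\Omega_i$.
 It then vanishes on every~$\Omega_j$ meeting~$\Omega_i$, and by connectedness on all of~$X$.
 This is excluded.
\end{proof}

\begin{lemma} \label{coherent_weights}
 Let $S$ be affinoid and $\cH$ a coherent sheaf on $X \times S$.
 There is $c \ge 0$ such that a line bundle~$L$ on~$X$ has a weight of level~$c$ whenever there is a nonzero homomorphism $\sigma \colon \cH_z \to L^{-1}$ for some $z \in S(K)$.
\end{lemma}

\begin{proof}
 Choose finitely many generators $h_{i,a}$ of $\cH(U_i \times S)$.
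 On $(U_i \cap U_j) \times S$ write each $h_{i,a}$ as a linear combination of the~$h_{j,b}$, and let $e^c$ bound all the coefficients.
 Then
 \[
  \|s\|_i = \max_a |\sigma(h_{i,a}|_z)(s)|
 \]
 is a weight of level~$c$.
\end{proof}

In particular every line bundle has a weight of some level.

Suppose now that $K$ is a complete extension of~$\Q_p$, and let $\widehat\cO$ be the completed structure sheaf on the pro-\'etale site of~$X$.
A continuous representation $\varrho \colon \pi_1(X) \to \GL_r(K)$ defines a locally free $\widehat\cO$-module~$\cV_\varrho$ by descent from the universal profinite \'etale cover $\widetilde X \to X$.

\begin{lemma} \label{flat_weights}
 If there is a nonzero homomorphism $\tau \colon L \otimes \widehat\cO \to \cV_\varrho$, then $L$ has a weight of level~$0$.
\end{lemma}

\begin{proof}
 Since $\pi_1(X)$ is compact, we may assume that $\varrho$ takes values in $\GL_r(\cO_K)$.
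 Over~$\widetilde X$ the map~$\tau$ has components $\tau_1,\dots,\tau_r$.
 For a local section~$s$ of~$L$ the number $\max_a |\tau_a(s)(\tilde x)|$ depends only on the image~$x$ of~$\tilde x$.
 This defines a seminorm on~$L$ over all of~$X$.

 Let $\widetilde U_i$ be the universal profinite \'etale cover of~$U_i$, and choose a lift $\widetilde U_i \to \widetilde X$.
 The cover~$\widetilde U_i$ is affinoid perfectoid, and $\widehat\cO(\widetilde U_i)$ is the completion, for the supremum norm, of the union of the rings of functions on the finite levels (\cite{Sch13}, proof of Proposition~4.8, and Lemma~4.10).
 Hence the seminorm is not identically zero, and the~$\tau_a$ are uniform limits of sections of~$L^{-1}$ on finite \'etale covers of~$U_i$.
 By Lemma~\ref{pushforward} the seminorm is psh on each~$U_i$.
\end{proof}

\subsection{Counting zeros}

\begin{proposition} \label{zeros}
 There is a constant $A > 0$ such that $|D| \le Ac$ for every effective divisor~$D$ on~$X$ for which $\cO(D)$ has a weight of level~$c$.
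\end{proposition}

\begin{proof}
 Let $m_i$ be the number of components of~$D$ meeting~$Z_i$, counted with multiplicity.
 As $|D| \le \sum_i m_i$, it suffices to bound~$m_i$ for a fixed~$i$.

 We begin with some choices that do not depend on~$D$.
 Let $h \colon U_i \to \D(1)$ be a Noether normalization.
 It is finite and flat, say of degree~$d$.
 The points of~$Z_i$ are interior points of~$U_i$, so their images reduce to closed points.
 Since $Z_i$ is connected and compact, after a translation we have $h(Z_i) \subseteq \D(r)$ for some $r \in |K^\times|$ with $r < 1$.
 Let $y_1,\dots,y_l$ be the points over the Gauss point of~$\D(r)$.
 They form the Shilov boundary of $h^{-1}(\D(r))$, and there are positive integers~$d_a$ with sum~$d$ such that
 \[
  |\Nm g|_{\D(r)} = \prod_a |g(y_a)|^{d_a} \qquad \text{for all } g \in \cO(U_i).
 \]
 For each~$a$ we choose an affinoid domain whose only Shilov point is~$y_a$, and inside it a nonempty open subset~$B_a$ of~$X$.
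 Then $\phi(y_a) \ge \phi_{B_a}$ for every psh function~$\phi$ on~$U_i$.

 Let $g$ be a nonzero section of $\cO(-kD)$ over~$U_i$.
 We factor $\Nm g$ into primes in the Tate algebra $\cO(\D(1))$.
 For a prime element~$q$ we have $\ord_q \Nm g \ge \sum_{P \mid q} \ord_P g$, the sum running over the primes of~$\cO(U_i)$ above~$q$.
 So at least $km_i$ of the factors have a zero in~$\D(r)$.
 For every~$q$ we have $|q - q(0)|_{\D(r)} \le r\,|q|_{\D(1)}$.
 If $q$ has a zero in~$\D(r)$, this implies $|q|_{\D(r)} \le r\,|q|_{\D(1)}$.
 As Gauss norms are multiplicative, we obtain
 \begin{equation} \label{schwarz}
  \prod_a |g(y_a)|^{d_a} \le r^{km_i}\, |\Nm g|_{\D(1)} \le r^{km_i}\, |g|_{U_i}^{\,d}.
 \end{equation}

 Now let $\phi = \max_j |g_j|^{1/k}$ with finitely many $g_j \in \cO(-kD)(U_i)$.
 There is an $\cO_K$-linear combination~$g$ of the~$g_j$ with $|g(y_a)| = \max_j |g_j(y_a)|$ for all~$a$.
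 Indeed, the residues of the coefficients only have to avoid finitely many proper linear subspaces, and the residue field is infinite.
 Thus \eqref{schwarz} gives
 \begin{equation} \label{schwarz_psh}
  \prod_a \phi(y_a)^{d_a} \le r^{m_i}\, \phi_{U_i}^{\,d},
 \end{equation}
 and the same holds for uniform limits of such functions, with varying~$k$.

 Given a weight of level~$c$ on~$\cO(D)$, let $\phi_j = \|1_D\|_j$ be the norms of the canonical section, and put $M = \max_j (\phi_j)_{U_j}$.
 The weight is nonzero on an open set, so $M > 0$.
 The function~$\phi_i$ satisfies~\eqref{schwarz_psh}.
 On the other hand, Proposition~\ref{harnack} gives $\phi_i(y_a) \ge e^{-A_{B_a}c} M$.
 Combining the two, we find
 \[
  m_i \log(1/r) \le c \sum_a d_a A_{B_a}. \qedhere
 \]
\end{proof}

\section{The degree and the Harder--Narasimhan filtration}

We keep the constant~$A$ of Proposition~\ref{zeros}.

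\begin{proposition} \label{degree}
 There is a homomorphism $\deg \colon \Pic(X) \to \R$ such that
 \begin{enumerate}
  \item[(i)] $\deg \cO(D) \ge |D|$ for every effective divisor~$D$, and
  \item[(ii)] $\deg L \le Ac$ whenever $L$ has a weight of level~$c$.
 \end{enumerate}
\end{proposition}

\begin{proof}
 For a line bundle~$L$ we put
 \[
  P(L) = \inf\{Ac - |D| \ :\ D \text{ is effective and } L(D) \text{ has a weight of level } c\}.
 \]
 We have $P(L) < \infty$ by Lemma~\ref{coherent_weights}, and $P(L \otimes L') \le P(L) + P(L')$ by Lemma~\ref{tensor_weights}.
 Proposition~\ref{zeros} says that $P(\cO) \ge 0$.
 Hence $P(L) + P(L^{-1}) \ge 0$, and $P$ is real valued.

 By subadditivity the limit $\overline P(L) = \lim_k P(L^k)/k$ exists and lies between $-P(L^{-1})$ and~$P(L)$.
 The function~$\overline P$ is subadditive and positively homogeneous.
 It vanishes on torsion elements and so defines a sublinear function on the $\Q$-vector space $\Pic(X) \otimes \Q$.
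 By the Hahn--Banach theorem, which holds for rational vector spaces with the usual proof, there is a homomorphism $\deg \le \overline P \le P$.

 Taking $D = 0$ gives~(ii).
 The trivial bundle has a weight of level~$0$, so $P(\cO(-D)) \le -|D|$, which gives~(i).
\end{proof}

We fix such a degree from now on.
It is additive in short exact sequences and nonnegative on torsion sheaves.
A nonzero torsion free sheaf is \emph{semistable} if no nonzero subsheaf has larger slope.

\begin{lemma} \label{destabilizing}
 Let $\cE \ne 0$ be a torsion free coherent sheaf.
 The slopes of its nonzero subsheaves attain a maximum, and one saturated subsheaf of maximal slope contains all the others.
\end{lemma}

\begin{proof}
 A subsheaf $\cF \subseteq \cE$ of rank $k > 0$ gives a nonzero homomorphism $\bigwedge^k (\cE^\vee) \to (\det \cF)^{-1}$.
 By Lemma~\ref{coherent_weights} and Proposition~\ref{degree}, the supremum~$\mu^*$ of all slopes is finite.

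 The slopes need not form a discrete set, so we have to show that $\mu^*$ is attained.
 Let $k$ be the largest rank for which the slopes of subsheaves of rank~$k$ have supremum~$\mu^*$.
 There is $\delta > 0$ such that subsheaves of larger rank have slope at most $\mu^* - \delta$.
 Put $\varepsilon = \delta/(2\rk \cE)$, and choose a saturated subsheaf~$\cF$ of rank~$k$ with $\mu(\cF) > \mu^* - \varepsilon$.
 For any subsheaf~$\cG$ with $\mu(\cG) > \mu^* - \varepsilon$ we have
 \[
  \deg(\cF + \cG) = \deg \cF + \deg \cG - \deg(\cF \cap \cG) > \mu^* \rk(\cF + \cG) - \delta.
 \]
 Therefore $\cF + \cG$ has rank~$k$, and $\cG \subseteq \cF$ because $\cF$ is saturated.
 If moreover $\cG$ has rank~$k$, then $\mu(\cG) \le \mu(\cF)$.
 Letting $\mu(\cG)$ tend to~$\mu^*$, we see that $\mu(\cF) = \mu^*$.
\end{proof}

For tensor products we follow the method of Ramanan and Ramanathan.
The input from invariant theory is the following statement (\cite{Kem78} and \cite{RR84}, Proposition~1.12).
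Let $F \supseteq K$ be a field of characteristic zero, let $V_1$ and~$V_2$ be $F$-vector spaces of dimensions $r_1$ and~$r_2$, and let $0 \ne w \in \bigwedge^k(V_1 \otimes V_2)$.
The line~$Fw$ determines flags and rational numbers
\[
 0 = V_{a,0} \subset \dots \subset V_{a,m_a} = V_a, \qquad \lambda_{a,1} > \dots > \lambda_{a,m_a} \qquad (a = 1,2),
\]
with $\sum_j \lambda_{a,j} \dim(V_{a,j}/V_{a,j-1}) = 0$, compatibly with isomorphisms and field extensions.
They come from the optimal destabilizing cocharacter of $\mathrm{SL}(V_1) \times \mathrm{SL}(V_2)$, and are trivial if $w$ is semistable.
Let $Q \subseteq \GL_{r_1} \times \GL_{r_2}$ be the standard parabolic subgroup of the same type.
The dimensions and the~$\lambda_{a,j}$ determine a $Q$-stable subspace $W' \subseteq \bigwedge^k(K^{r_1} \otimes K^{r_2})$ such that $w \in W' \otimes F$ in all bases adapted to the flags.
Finally, there is a form~$f$ of some degree $N > 0$ on~$W'$ with $f(w) \ne 0$ and
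\begin{equation} \label{semiinvariant}
 f(gw') = f(w') \prod_{a,j} \det(g_{a,j})^{N(k/r_a + \lambda_{a,j})} \qquad (g \in Q,\ w' \in W'),
\end{equation}
where the $g_{a,j}$ are the diagonal blocks of~$g$ and the exponents are integers.

\begin{proposition} \label{tensor}
 Suppose $K$ has characteristic zero.
 If $\cE_1$ and~$\cE_2$ are semistable, so is $\cE_1 \otimes \cE_2$ modulo torsion.
\end{proposition}

\begin{proof}
 Let $\cF$ be a subsheaf of rank $k > 0$.
 The space~$X$ may have no nonconstant meromorphic functions, so we work with the fraction fields~$F_i$ of the rings~$\cO(U_i)$.
 Over~$F_i$ the sheaf $\det \cF$ gives a line as above, hence flags, hence saturated filtrations of $\cE_1|_{U_i}$ and $\cE_2|_{U_i}$.
 The function field of a component of $U_i \cap U_j$ extends both $F_i$ and~$F_j$.
 So the filtrations glue to saturated filtrations $\cE_{a,\bullet}$ of~$\cE_a$, and the numerical data are the same on all charts.
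 Write $\cG_{a,j} = \cE_{a,j}/\cE_{a,j-1}$.

 We choose the form~$f$ on one chart and use it on all of them.
 By~\eqref{semiinvariant} the values $f(w)$ define a nonzero meromorphic homomorphism
 \[
  (\det \cF)^{N} \dashrightarrow \bigotimes_{a,j} (\det \cG_{a,j})^{N(k/r_a + \lambda_{a,j})}.
 \]
 At a prime of height one in~$\cO(U_i)$ we can choose adapted bases over the local ring, and a generator of $\det \cF$ then has integral coordinates.
 So the homomorphism has no poles.
 Proposition~\ref{degree}~(i) yields
 \[
  \deg \cF \le k\big(\mu(\cE_1) + \mu(\cE_2)\big) + \sum_{a,j} \lambda_{a,j} \deg \cG_{a,j}.
 \]
 For each~$a$, summation by parts and semistability give
 \[
  \sum_j \lambda_{a,j} \deg \cG_{a,j} = \sum_{j < m_a} (\lambda_{a,j} - \lambda_{a,j+1})\big(\deg \cE_{a,j} - \mu(\cE_a) \rk \cE_{a,j}\big) \le 0.
 \]
 Hence $\mu(\cF) \le \mu(\cE_1) + \mu(\cE_2)$, which is the slope of the tensor product.
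\end{proof}

Now let $K$ be a complete extension of~$\Q_p$.
By \cite{Heu25}, a lift of~$X$ to $B^+_{\mathrm{dR}}/\xi^2$ and an exponential for~$K$ induce an exact tensor equivalence between Higgs bundles on~$X$ and finite locally free $\widehat\cO$-modules.
A Higgs line bundle $(L,\eta)$ corresponds to the twist of $L \otimes \widehat\cO$ by a topologically torsion line bundle, which is of the form~$\cV_\chi$ for a continuous character~$\chi$ of~$\pi_1(X)$ (see \cite{Heu24}).
A Higgs bundle is \emph{semistable} if the slope inequality holds for all subsheaves stable under the Higgs field.

\begin{proposition} \label{higgs}
 The Higgs bundle $(\cE,\vartheta)$ corresponding to~$\cV_\varrho$ is semistable of degree zero.
\end{proposition}

\begin{proof}
 Let $\cF \subseteq \cE$ be a $\vartheta$-stable subsheaf of rank $k > 0$.
 We claim that $\deg \cF \le 0$, and may assume that $\cF$ is saturated.
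 Then $L = \det \cF$ is a saturated subsheaf of $\bigwedge^k \cE \subseteq \cE^{\otimes k}$ stable under the Higgs field.
 We thus have a nonzero morphism of Higgs bundles $(L,\eta) \to (\cE,\vartheta)^{\otimes k}$.
 It corresponds to a nonzero homomorphism
 \[
  L \otimes \widehat\cO \longrightarrow \cV_{\chi^{-1} \otimes \varrho^{\otimes k}}.
 \]
 By Lemma~\ref{flat_weights} and Proposition~\ref{degree}~(ii) we get $\deg L \le 0$.
 In particular $\deg \cE \le 0$.
 The same argument for the dual representation gives $\deg \cE \ge 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
 Part~(a) is Proposition~\ref{degree}~(i).
 For~(b) we apply Lemma~\ref{coherent_weights} to $L^{-1}$ and to~$L$, and use Proposition~\ref{degree}~(ii).

 For~(c), let $\cF \subseteq \cE$ be the subsheaf of Lemma~\ref{destabilizing}.
 It is semistable, and all nonzero subsheaves of the torsion free sheaf $\cE/\cF$ have slope less than~$\mu(\cF)$.
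 Induction on the rank gives a filtration as required.
 Conversely, in any such filtration the first step has maximal slope and contains every subsheaf of that slope, as one sees by intersecting a subsheaf with the filtration.
 So the first step is~$\cF$, and uniqueness also follows by induction.

 Parts (d) and~(e) are Propositions \ref{tensor} and~\ref{higgs}.
\end{proof}

\begin{remark}
 Our degree depends on the covering and on the choice made in the Hahn--Banach theorem.
 We prove no analogue of the uniqueness of a Gauduchon metric in its conformal class, and no Kobayashi--Hitchin correspondence.
 Part~(e) of Theorem~\ref{main} is a necessary condition only.

 Over~$\mathbb C_p$ the group $\pi_1(X)$ is expected to be topologically finitely generated.
 This is discussed by Achinger, H\"ubner, Lara, and Stix \cite{AHLS26}, who study the tame quotient and point out that \'etale covers of a proper space can be wildly ramified along the special fibre of a model.
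 Theorem~\ref{ramification} constrains this wild ramification uniformly, but it does not prove finite generation, and we leave that question open.
\end{remark}

\end{document}
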